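\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,tikz}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\TT}{\mathcal T}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[The spectrum of the pinwheel tiling]{The pinwheel tiling has singular spectrum and no sharp rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectral type of the Conway--Radin pinwheel tiling. Away from the origin, its dynamical spectrum is concentrated on a family of circles whose radii form a set of Hausdorff dimension zero, and no single circle has positive mass. Thus pinwheel diffraction has neither an absolutely continuous part nor sharp rings. The proof rests on the fact that a large pinwheel supertile agrees, outside a small part of its area, with a crystal having square symmetry. We obtain this by showing that two suitably aligned triangles merge almost everywhere under repeated subdivision.
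\end{abstract}

\maketitle

\section{Introduction}

A right triangle with legs $1$ and $2$ can be cut into five congruent triangles similar to itself. Repeatedly expanding and cutting produces the pinwheel tilings of Conway and Radin \cite{Radin94}. The pieces are turned through an irrational angle at each step, so the tiles of a pinwheel tiling point in infinitely many directions.

\subsection{Overview of the field.}
The long-range order of a tiling is measured by its diffraction, which is part of the spectrum of the translation action on its tiling space \cite{Dworkin,BL}. For substitution tilings with finitely many tile orientations there is a well-developed theory, described in \cite{BG}. In particular, the coincidence conditions of Dekking \cite{Dekking}, Solomyak \cite{Sol}, and Lee, Moody and Solomyak \cite{LMS} detect pure point spectrum.

The pinwheel is the standard example outside this theory. Radin showed that its tiling space is uniquely ergodic and that its statistics are invariant under rotations \cite{Radin95}. Moody, Postnikoff and Strungaru proved that its diffraction is circularly symmetric, so that the only Bragg peak is at the origin \cite{MPS}. This leaves three possible components: sharp rings, an absolutely continuous part, and a part that is singular and continuous in the radial direction. Baake, Frettl\"oh and Grimm found that the pinwheel is built on rotated square lattices, and that its numerical diffraction resembles the rings produced by a powder of square crystals \cite{BFG1,BFG2}; see also \cite{GD}. As far as we know, it has remained open which of the three components occur.

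Our starting point is the work of Frank, Webster and Whittaker \cite{FWW}, who redraw substitution tilings without changing their local derivability class and single out the pinwheel as a case beyond their setting. Their construction grew out of a fractal version of the pinwheel \cite{FW}. The results below apply to that version too, since the spectrum does not depend on how the tiles are drawn.

\subsection{Results.}
Let $(\Omega,\mu)$ be the pinwheel tiling space with its invariant probability measure. For $f\in L^2(\Omega,\mu)$, let $\sigma_f$ be the spectral measure of $f$ under translations.

\begin{thm}\label{main}
There is a Borel set $\RR\subset(0,\infty)$ of Hausdorff and packing dimension zero such that, for every $f\in L^2(\Omega,\mu)$ of mean zero,
\begin{enumerate}
\item $\sigma_f$ is concentrated on $\{k: |k|\in\RR\}$, and
\item $\sigma_f(\{k:|k|=r\})=0$ for every $r\ge0$.
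\end{enumerate}
In particular, the pinwheel has purely singular continuous spectrum on the orthogonal complement of the constants.
\end{thm}

\begin{cor}\label{diffraction}
Decorate each pinwheel tile with a finite complex measure, by a rule that depends on a bounded neighborhood of the tile and commutes with rotations and translations. Then the diffraction measure has the form
\[
I\delta_0+\int_0^\infty m_r\,d\rho(r),
\]
where $m_r$ is the uniform probability measure on the circle $|k|=r$, and $\rho$ has no atoms and is concentrated on $\RR$. There is no absolutely continuous part and there are no sharp rings.
\end{cor}

Thus only the third component occurs. The analogy with a square crystal is nonetheless correct on every large supertile, and Theorem \ref{crystal} gives it a precise form. The crystal changes from one scale to another, rarely enough to make the spectrum singular but often enough to destroy every ring.

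\subsection{Methodology: an example.}
Figure \ref{fig} shows a triangle $A$ cut into five pieces. The two pieces along its bottom side differ by a translation by $5$. Hence $A$ and $B=A-5$ have a piece $X$ in common, and on $X$ all their further subdivisions agree.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.85]
\fill[black!8] (0,0) rectangle (5,5);
\draw[thin] (1,0)--(1,4) (1,1)--(3,1)--(3,0) (1,0)--(3,1)
 (0,4)--(2,4) (0,2)--(1,2) (0,4)--(1,2);
\draw[thin] (6,0)--(6,2) (6,1)--(8,1)--(8,0) (6,0)--(8,1);
\draw[very thick] (0,0)--(10,0)--(0,5)--cycle
 (0,0)--(2,4)--(5,0)--(1,2) (5,0)--(6,2);
\node[below] at (0,0) {$(0,0)$};
\node[below] at (5,0) {$(5,0)$};
\node[below] at (10,0) {$(10,0)$};
\node[below] at (2.5,0) {$X$};
\node[left] at (0,3) {$Y$};
\end{tikzpicture}
\caption{The triangle $A$ and its five children, three of which are subdivided again. The children $X$ and $Y$ have their hypotenuses on the bottom and left sides of the shaded square.}\label{fig}
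\end{figure}

This is an overlap coincidence in the sense of \cite{Sol}. The new difficulty is that elsewhere the subdivisions of $A$ and $B$ turn in different directions, and infinitely many types of overlap appear. We show that their relative angle behaves like a recurrent random walk, and that each return to zero gives a chance of coincidence. The two subdivisions therefore merge almost everywhere.

It follows that a large supertile is close to a crystal. Its Fourier transform then lies near a lattice at most scales, which gives dimension zero. To exclude rings we use the quarter-turn symmetry of the crystal. Four waves in perpendicular directions share a single envelope, and they can all keep the same wavelength only if this envelope is constant. The wandering of the tile orientations prevents that.

\subsection{Organization of the paper.}
Section \ref{defs} contains the definitions and reduces the problem to functions on supertiles. In Section \ref{overlaps} we show that every overlap of aligned tiles leads to a coincidence, and in Section \ref{merging} we estimate the rate of merging. The approximating crystals are constructed in Section \ref{crystals}. The two parts of Theorem \ref{main} are proved in Sections \ref{dimension} and \ref{rings}. Beyond standard analysis and the basic properties of $\Omega$, the only outside input is Baker's bound for linear forms in logarithms.

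\section{Tiling definitions}\label{defs}

In this section we fix coordinates for the substitution and describe the functions whose spectra we study. The letter $C$ denotes absolute constants, and $C_f$ denotes constants that may depend on $f$. Their values may change from line to line.

\subsection{Tiles and subtiles}
Identify the plane with $\C$, and put $\lambda=\sqrt5$ and $\zeta=(2+i)/(2-i)$. Since $2+i$ and $2-i$ are non-associate Gaussian primes, $\zeta$ is not a root of unity. A \emph{unit} is a power of $i$.

Let $T$ be the triangle with vertices $0,2,i$. A \emph{tile} is a triangle
\[
[c,u,+]=c+uT\qquad\text{or}\qquad[c,u,-]=c+u\overline T,
\]
with $c,u\in\C$ and $|u|=\lambda^N$ for an integer $N$. We call $N$ its \emph{level}, $u$ its \emph{multiplier}, and $\pm$ its \emph{sign}. A tile $t$ of level $N$ has area $|t|=5^N$. The \emph{children} of $(2+i)T$ are
\begin{equation}\label{rule}
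[2i,-i,-],\quad [i,1,-],\quad [2+2i,1,-],\quad [i,1,+],\quad [2+2i,-1,+].
\end{equation}
The children of any other tile are obtained from these by a similarity. Subdividing a tile $n$ times gives its \emph{subtiles of depth $n$}.

\begin{lemma}\label{walk}
Let $z$ be uniformly distributed in a tile with multiplier $u$. Let $\ep_n=\pm1$ be the sign of the subtile of depth $n$ containing $z$, and put $\alpha_n=\#\{0\le l<n:\ep_l=1\}$. Up to a unit, this subtile has multiplier $u(2+i)^{-\alpha_n}(2-i)^{\alpha_n-n}$. Moreover, for $n\ge1$,
\[
\E\ep_n=(-\tfrac15)^n\ep_0,\qquad \E(\alpha_n-\tfrac n2)^2\le Cn,\qquad \max_m\Prob(\alpha_n=m)\le Cn^{-1/2}.
\]
\end{lemma}

\begin{proof}
The multiplier is read off from \eqref{rule} and its complex conjugate. The signs form a Markov chain that changes state with probability $3/5$, which gives the first two formulas. Given the signs at even times, those at odd times are independent, and each is positive with probability between $4/13$ and $9/13$. The last formula is then the usual bound for sums of independent Bernoulli variables.
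\end{proof}

\begin{definition}
A tile $t=[c,u,\pm]$ of level $N$ is \emph{aligned} if $c\in u\Z[i]$ and $u$ is a unit times $(2+i)^a(2-i)^{N-a}$ for some $a\in\Z$. We call $a=a(t)$ its \emph{index}. For aligned tiles of the same level we put $\Delta(t,t')=a(t')-a(t)$.
\end{definition}

By \eqref{rule}, subtiles of aligned tiles are aligned. Passing to a child lowers the index by one if the parent is positive, and preserves it if the parent is negative.

\subsection{The tiling space and its spectrum}
The space $\Omega$ consists of the tilings by tiles of level $0$ in which every finite patch is congruent to a patch of subtiles of a single tile. We use two standard facts \cite{Radin94,Radin95,MPS}. For every $N\ge0$, each $\TT\in\Omega$ is the subdivision of a unique element of $\lambda^N\Omega$, whose tiles are called the \emph{supertiles} of level $N$. Also, $\Omega$ has a unique translation-invariant probability measure $\mu$.

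By uniqueness, $\mu$ is ergodic and invariant under all isometries. So the supertile of level $N$ containing the origin has a uniformly distributed sign and direction, and the origin is uniformly distributed in it.

Write $e_k(z)=\exp(2\pi i\operatorname{Re}\bar kz)$. The spectral measure of $f\in L^2(\Omega,\mu)$ is defined by
\[
\int f(\TT-z)\overline{f(\TT)}\,d\mu(\TT)=\int e_k(z)\,d\sigma_f(k).
\]
Let $\rho_f$ be the image of $\sigma_f$ under $k\mapsto|k|$.

\begin{definition}
Let $J\ge0$ and let $\Phi_+,\Phi_-$ be bounded measurable functions on $T$. For a tile $t$ of level $J$ and sign $\pm$, let $F_t$ be the function on $t$ obtained from $\Phi_\pm$ by the similarity $T\to t$. The associated \emph{observable} is $f(\TT)=F_t(0)$, where $t$ is the supertile of level $J$ containing the origin. For a tile $S$ of level $N\ge J$, let $F_S$ equal $F_t$ on each subtile $t$ of level $J$, and zero outside $S$.
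\end{definition}

If $S$ is a supertile of $\TT$, then $f(\TT-z)=F_S(z)$ on $S$. We have $F_{\gamma S}=F_S\circ\gamma^{-1}$ for orientation-preserving isometries $\gamma$. By Lemma \ref{walk}, $\|F_S\|_2^2/|S|\to\|f\|_2^2$ as $N\to\infty$.

\begin{lemma}\label{reduce}
Suppose $B\subset(0,\infty)$ is a Borel set and $\rho_g(B)>0$ for some $g\in L^2(\Omega,\mu)$. Then for every $\ep>0$ there is an observable $f$ with $\|f\|_2=1$ and $\rho_f(B)\ge1-\ep^2$.
\end{lemma}

\begin{proof}
The spectral subspace of $\{k:|k|\in B\}$ is nonzero and invariant under rotations. So it contains a unit vector on which rotations act by a character. The spectral multiplier $k/|k|$ is unitary on this subspace, and a suitable power of it turns that vector into a rotation-invariant one.

The distance from the origin to the boundary of its supertile of level $J$ tends to infinity in probability. Hence the $\sigma$-algebras generated by these supertiles increase to the Borel $\sigma$-algebra, modulo null sets. Conditional expectations of our vector on these $\sigma$-algebras, truncated and normalized, are observables converging to it.
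\end{proof}

For an observable $f$, let $\nu_N$ be the image of $|S|^{-1}|\widehat F_S(k)|^2dk$ under $k\mapsto|k|$, averaged over the two signs of a tile $S$ of level $N$. Both $\nu_N$ and $\rho_f$ have mass $\|f\|_2^2$. We write $B^\eta$ for the closed $\eta$-neighborhood of a set $B$.

\begin{lemma}\label{transfer}
Let $N\ge J$, $K\ge1$ and $\eta=\lambda^{K-N}$. For every closed $B\subset[0,\infty)$,
\[
\rho_f(B^\eta)\ge\nu_N(B)-C_f\lambda^{-K/2},\qquad \nu_N(B^\eta)\ge\rho_f(B)-C_f\lambda^{-K/2}.
\]
\end{lemma}

\begin{proof}
Rescale a fixed smooth radial function to obtain $\chi$ with $\|\chi\|_2=1$, supported in the disc of radius $R=\lambda^{N-K/2}$. Then
\begin{align*}
(\sigma_f*|\widehat\chi|^2)(k)&=\int_\Omega\Big|\int f(\TT-z)\chi(z)\overline{e_k(z)}\,dz\Big|^2d\mu(\TT),\\
(|\widehat F_S|^2*|\widehat\chi|^2)(k)&=\int_\C\Big|\int F_S(z)\chi(z-y)\overline{e_k(z)}\,dz\Big|^2dy.
\end{align*}
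Divide the second line by $|S|$ and average over the sign and direction of $S$. By our description of $\mu$, positions at distance more than $R$ from the boundary of the supertile now contribute equally to the two lines. By Plancherel's theorem, the remaining positions contribute total mass at most $C_fR\lambda^{-N}=C_f\lambda^{-K/2}$. Finally, convolution with $|\widehat\chi|^2$ moves all but a fraction $C(R\eta)^{-2}=C\lambda^{-K}$ of the mass by less than $\eta/2$.
\end{proof}

\section{The combinatorics of overlaps}\label{overlaps}

Two tiles \emph{overlap} if their interiors meet. The aim of this section is the following coincidence property.

\begin{prop}\label{coincidence}
Any two overlapping aligned tiles of the same level have a common subtile.
\end{prop}

We treat $\Delta=0$ by a finite check, and then show how to reach $\Delta=0$ from any other value.

\subsection{Tiles of equal index}
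A \emph{dash} of a tile is its short leg or one of the two halves of its long leg. Three facts can be read off from \eqref{rule}.
\begin{itemize}
\item Every dash of a tile is the hypotenuse of a child of the opposite sign.
\item The hypotenuse of a positive tile consists of five dashes of children. Starting from the short leg, these children have signs $-,+,+,-,-$.
\item Five dashes of children cross the interior of a tile, and each is a dash of children on both of its sides. These \emph{inner dashes} are the two halves of the altitude to the hypotenuse, the two halves of the segment joining the midpoints of the altitude and the long leg, and the perpendicular from the midpoint of the long leg to the hypotenuse.
\end{itemize}

\begin{lemma}\label{dash}
Two tiles that have a common dash and lie on the same side of it have a common subtile.
\end{lemma}

\begin{proof}
Each tile has a child with the dash as hypotenuse. If the two signs are equal, these children coincide. Otherwise they are mirror images in the perpendicular bisector of their hypotenuse. Along that hypotenuse their own children have signs $-,+,+,-,-$ and $+,+,-,-,+$. In the second position we find two tiles of equal sign on the same side of a common dash, and the first case applies.
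\end{proof}

\begin{lemma}\label{zero}
Proposition \ref{coincidence} holds when $\Delta(t,t')=0$.
\end{lemma}

\begin{proof}
After a similarity, both tiles have their vertices in $5\Z[i]$, have legs of lengths $5$ and $10$, and overlap inside the square $Q=[0,5]^2$. Put $A=5T$ and $B=5T-5$. Every such tile that overlaps $Q$ is $gA$ or $gB$ for a symmetry $g$ of $Q$. We may therefore assume the pair is $(A,gA)$, $(A,gB)$ or $(B,gB)$.

Within $Q$, the tiles $A$ and $B$ are given by $x+2y\le10$ and $x+2y\le5$. The bottom side of $Q$ is a dash of both, and the left side is a dash of $A$. If some side of $Q$ is a dash of both tiles in the pair, Lemma \ref{dash} applies. We list what remains, writing $g$ as the image of $(x,y)$.

For $(A,gA)$ there remain $(5-x,5-y)$ and $(5-y,5-x)$. For $(A,gB)$ there remain the four maps sending the bottom side to the top or the right, of which $(5-x,5-y)$ gives no overlap in $Q$. For $(B,gB)$ there remain the six maps that move the bottom side. Of these, $(x,5-y)$, $(5-x,5-y)$ and $(5-y,5-x)$ give no overlap in $Q$, while $(y,5-x)$ and $(5-y,x)$ are mutually inverse and give congruent pairs. This leaves seven cases.
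\[
\begin{array}{c|c|c|c|c}
\text{pair}&g&\text{depth}&d&g^{-1}d\\\hline
(A,gA)&(5-x,5-y)&1&(2,4)\,(4,3)&(3,1)\,(1,2)\\
(A,gA)&(5-y,5-x)&2&(1,4)\,(2,4)&(1,4)\,(1,3)\\
(A,gB)&(x,5-y)&2&(1,3)\,(1,4)&(1,2)\,(1,1)\\
(A,gB)&(5-y,x)&1&(5,0)\,(3,1)&(0,0)\,(1,2)\\
(A,gB)&(5-y,5-x)&3&(4,3)\,(4.4,2.8)&(2,1)\,(2.2,0.6)\\
(B,gB)&(5-y,x)&1&(5,0)\,(3,1)&(0,0)\,(1,2)\\
(B,gB)&(y,x)&2&(1,1)\,(2,1)&(1,1)\,(1,2)
\end{array}
\]
In each row the segment $d$, given by its endpoints, is a dash of a subtile of the first tile at the stated depth. It is also a dash of subtiles of the second tile, on both of its sides, at the same depth. So Lemma \ref{dash} applies in every case.

To verify the table, refer to Figure \ref{fig}. The tile $X$ with vertices $(1,2)$, $(5,0)$, $(0,0)$ is a child of both $A$ and $B$. The tile $Y$ with vertices $(2,4)$, $(0,0)$, $(0,5)$ is a child of $A$.

At depth $1$, the segments $d$ are halves of the long leg of $X$ or of the child of $A$ with vertices $(6,2)$, $(2,4)$, $(5,0)$. The segments $g^{-1}d$ are inner dashes of $A$ in the first row and of $B$ in the other two. At depth $2$, all the listed segments are inner dashes of $X$ or $Y$.

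At depth $3$, the segment $(4,3)\,(6,2)$ is a dash of a child of $A$, hence the hypotenuse of a subtile of depth $2$, and $d$ is its first fifth. The segment $g^{-1}d$ is an inner dash of the child of $X$ with vertices $(1,1)$, $(3,1)$, $(1,0)$.
\end{proof}

\subsection{Tiles of different index}
Let $t$ be a positive tile. Call a subtile \emph{pure} if it and all its ancestors in $t$ are positive. Let $\KK(t)$ be the set of points that lie in pure subtiles of every depth. Put
\[
w=\frac1{2+i},\qquad p=0.7+0.4i,\qquad b=0.3+0.1i.
\]
The two positive children of $T$ are its images under $z\mapsto w(z+i)$ and $z\mapsto w(2+2i-z)$. These maps send $p$ to $p-bw$ and $p+bw$, so
\begin{equation}\label{cantor}
\KK(T)=\Big\{p+b\sum_{q\ge1}y_qw^q: y_q=\pm1\Big\}.
\end{equation}
This set lies within $0.12$ of the points $0.84+0.38i$ and $0.56+0.42i$, both of which are more than $0.17$ from $\partial T$. Hence $\KK(t)$ lies in the interior of $t$.

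If the sequences of two points of $\KK(T)$ first differ at position $q$, then their distance $d$ satisfies
\begin{equation}\label{gap}
1.1\cdot2|b||w|^{q+1}\le d\le0.81\cdot2|b||w|^{q-1}.
\end{equation}
The upper bound holds because $|w|/(1-|w|)<0.81$. For the lower bound, the real parts of $w,w^2,w^3,w^4$ are $0.4$, $0.12$, $0.016$, $-0.0112$, and $\sum_{l\ge5}|w|^l<0.0324$. So $|w+\sum_{l\ge2}d_lw^l|>0.22=1.1|w|^2$ whenever all $d_l\in\{0,\pm1\}$.

The next lemma rests on the rigidity of self-similar sets under isometric embeddings, a theme studied in \cite{EKM}. We need a quantitative form, and for this we use Baker's theorem \cite[Theorem 3.1]{Baker}. As $\zeta$ is algebraic and not a root of unity, that theorem gives
\begin{equation}\label{baker}
|\zeta^m-1|\ge|m|^{-C}\qquad(m\in\Z,\ |m|\ge2).
\end{equation}

\begin{lemma}\label{steer}
Let $t,t'$ be aligned tiles of the same level, with $t$ positive, $\KK(t)\cap t'\ne\varnothing$ and $D=\Delta(t,t')\ne0$. Then there are subtiles $s\subset t$ and $s'\subset t'$, of equal depth at most $C\log(2+|D|)$, such that $s$ is positive, $\KK(s)\cap s'\ne\varnothing$ and $\Delta(s,s')=D+1$.
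\end{lemma}

\begin{proof}
Suppose there is no such pair of depth at most $n$, where $n$ exceeds a large absolute constant. We will bound $n$.

Take $x\in\KK(t)\cap t'$. Follow the pure subtiles of $t$ containing $x$, together with any nested sequence of subtiles of $t'$ containing $x$. The value of $\Delta$ stays equal to $D$ while the second sequence is positive, and becomes $D+1$ one step after its first negative tile. So the second sequence is positive at all depths less than $n$. In particular $t'$ is positive, and we apply a similarity to make $t'=T$. We have shown that every point of $\KK(t)\cap T$ is within $\lambda^{2-n}$ of $\KK(T)$.

Since $\KK(T)$ is interior to $T$, there is an absolute constant $n_0$ such that a pure subtile $t_0\subset t$ of depth $n_0$ lies inside $T$. Then
\[
\KK(t_0)=\Big\{p_0+\upsilon b\sum_{q>n_0}y_qw^q:y_q=\pm1\Big\},
\]
where $p_0\in\C$ and $\upsilon$ is a unit times $\zeta^{-D}$.

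Put $n_1=n-n_2$, where $n_2$ is a large absolute constant. For each choice of signs $y=(y_q)_{n_0<q\le n_1}$, take the point of $\KK(t_0)$ obtained by setting all later signs equal to $1$. Choose a point of $\KK(T)$ within $\lambda^{2-n}$ of it, and let $(x_q(y))_{q\ge1}$ be its sequence in \eqref{cantor}.

Changing the single sign $y_q$ moves the first point by $2|b||w|^q$. If $n_2$ is large enough, the second point moves the same distance to within five percent. By \eqref{gap}, its sequence changes first at position $q$ exactly. Consequently $x_q$ is independent of $y$ for $q\le n_0$, and
\[
x_q(y)=y_q\,\phi_q(y_{n_0+1},\dots,y_{q-1})\qquad(n_0<q\le n_1)
\]
for some functions $\phi_q$ with values $\pm1$. Now multiply the relation
\[
p_0+\upsilon b\sum_{n_0<q\le n_1}y_qw^q=p+b\sum_{1\le q\le n_1}x_q(y)w^q+O(\lambda^{-n})
\]
by $y_{n_0+1}$ and average over $y$. In each sum only the term $q=n_0+1$ survives, giving $\upsilon=\pm1+O(\lambda^{-n})$. Thus $|\zeta^{4D}-1|\le C\lambda^{-n}$, and \eqref{baker} yields $n\le C\log(2+|D|)$.
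\end{proof}

\begin{proof}[Proof of Proposition \ref{coincidence}]
By Lemma \ref{zero}, it is enough to find overlapping subtiles of equal depth with $\Delta=0$. Suppose there are none. Complex conjugation reverses the sign of $\Delta$, so we may assume $\Delta(t,t')<0$. Since $\Delta$ changes by at most one at each subdivision, it is negative for all overlapping subtiles of equal depth.

Choose a positive subtile $s$ of $t$ inside $t\cap t'$, and a subtile $s'$ of $t'$ of the same depth that meets $\KK(s)$. Repeated use of Lemma \ref{steer} raises $\Delta$ to zero. The resulting tiles overlap, because $\KK$ is interior to its tile. This is a contradiction.
\end{proof}

\section{The rate of merging}\label{merging}

We now show that common subtiles fill almost all of an overlap, at a polynomial rate.

\begin{thm}\label{merge}
There is $c_1>0$ with the following property. If $t,t'$ are aligned tiles of the same level and $n\ge1$, then the points of $t\cap t'$ that lie in no common subtile of depth at most $n$ have total area at most
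\[
C\,(1+|\Delta(t,t')|)\,n^{-c_1}\,|t|.
\]
\end{thm}

Fix a subtile $s$ of $t$ that is contained in $t'$, and let $z$ be uniformly distributed in $s$. Let $s_k$ be the subtile of $s$ of depth $k$ containing $z$, and let $s_k'$ be the subtile of $t'$ of the same level containing $z$. Write $\ep_k,\ep_k'$ for their signs and $\Delta_k=\Delta(s_k,s_k')$, so that $\Delta_{k+1}-\Delta_k=(\ep_k-\ep_k')/2$. Let $\FF_k$ be the $\sigma$-algebra generated by $s_k$.

\begin{lemma}\label{martingale}
There are an absolute constant $C_0\ge1$ and a martingale $(M_k,\FF_k)$ such that $|M_k-\Delta(s_k,s')|\le C_0$ for every subtile $s'$ of $t'$ that overlaps $s_k$ and has the same level.
\end{lemma}

\begin{proof}
Put $\theta=\arg(2+i)$. Modulo $\pi/2$, the sides of an aligned tile of level $N$ and index $a$ have directions among $(2a-N)\theta+\{0,\pm\theta\}$. Since $\theta/\pi$ is irrational, two aligned tiles of equal level that share a boundary segment have indices differing by at most one. Only boundedly many tiles $s'$ overlap the convex set $s_k$, and any two are joined by a chain of such tiles sharing segments. So their indices differ by at most $C$.

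For $l\ge k$, Lemma \ref{walk} gives $|\E(\ep_l\mid\FF_k)|\le5^{k-l}$. Apart from a fraction $C\lambda^{(k-l)/2}$ of its area, $s_k$ is a union of subtiles of $t'$ that are $\lfloor(l-k)/2\rfloor$ levels below it. Applying Lemma \ref{walk} to these gives $|\E(\ep_l'\mid\FF_k)|\le C\lambda^{(k-l)/2}$. Therefore
\[
M_k=\lim_{l\to\infty}\E(\Delta_l\mid\FF_k)
\]
exists and is within $C$ of $\E(\Delta_k\mid\FF_k)$. The convergence is uniform, so $M_k$ is a martingale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{merge}]
We take $C_0$ to be an integer. The increments of $M$ are at most $3C_0$. Put $C_1=10C_0$, and let $\tau_0$ be the first $k$ for which $s_k$ is a subtile of $t'$.

Up to similarity there are only finitely many overlapping aligned pairs of equal level with $|\Delta|\le C_1+C_0$. Indeed, after one tile is made equal to $T$, the other has one of finitely many multipliers $\upsilon$, and its vertices are bounded points of the discrete group $\Z[i]+\upsilon\Z[i]$. By Proposition \ref{coincidence}, there is thus an absolute $l_0$ such that
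\[
\Prob(\tau_0\le k+l_0\mid\FF_k)\ge5^{-l_0}\quad\text{whenever }|M_k|\le C_1.
\]
Summing over $k$, the number $V=\#\{k<\tau_0:|M_k|\le C_1\}$ satisfies $\E V\le l_05^{l_0}$.

Fix $H\ge2$, and let $\tau$ be the minimum of $\tau_0$ and the first $k$ with $|M_k|\ge H$. When $|M_k|>C_1$ the martingale cannot change sign in one step, so $|M_{k+1}|-|M_k|$ has conditional mean zero. Hence $\E|M_{\tau\wedge n}|\le|M_0|+3C_0\E V$, and
\begin{equation}\label{escape}
\Prob(|M_{\tau\wedge n}|\ge H)\le(|M_0|+C)/H.
\end{equation}

Next we bound $\E\tau$, assuming $|M_0|<H$. Suppose $C_1<|M_k|<H$. Take a positive child of $s_k$ and a subtile of $t'$ of the same level that meets its set $\KK$. Apply Lemma \ref{steer} to this pair $2C_0+2$ times; by the choice of $C_1$, the value $\Delta=0$ is never reached. We obtain a subtile of $s_k$, of depth at most $l=\lceil C\log H\rceil$, on which $M$ is at least $M_k+1$. Its conditional probability is at least $5^{-l}$. On it, either $\tau\le k+l$ or the stopped martingale has moved by at least one. Therefore
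\begin{align*}
\Prob(k<\tau)\le{}&\Prob(k<\tau_0,\ |M_k|\le C_1)\\
&+5^l\Big(\Prob(k<\tau\le k+l)+\E(M_{\tau\wedge(k+l)}-M_{\tau\wedge k})^2\Big).
\end{align*}
Sum over $k$, using orthogonality of martingale increments and $|M_{\tau\wedge k}|\le H+3C_0$. This gives
\[
\E\tau\le\E V+5^l\,l\,\big(1+(H+3C_0)^2\big)\le H^{C}.
\]
Together with \eqref{escape}, we obtain $\Prob(\tau_0>n)\le(|M_0|+C)/H+H^C/n$. This is also true, trivially, when $|M_0|\ge H$. Taking $H$ to be a small power of $n$ gives
\begin{equation}\label{tail}
\Prob(\tau_0>n)\le C(1+|M_0|)n^{-c}
\end{equation}
for an absolute $c>0$.

Finally, consider the subtiles of $t$ of depth $m=\lceil2\log n\rceil$, for large $n$. Those that meet $\partial t'$ have total area at most $C\lambda^{-m}|t|\le C|t|/n$. Each remaining one that meets $t'$ can serve as $s$, with $|M_0|\le|\Delta(t,t')|+m+C_0$. Applying \eqref{tail} with $n-m$ in place of $n$ proves the theorem, with $c_1=\min(c,1)/2$.
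\end{proof}

\section{Constructing crystals from supertiles}\label{crystals}

In this section we turn merging into approximate periodicity. Put $\beta=\min(c_1/2,1/4)$.

\begin{definition}
Let $\Lambda=v\Z[i]$ be a square lattice. A \emph{$\Lambda$-crystal} is a locally square-integrable function $P$ on the plane that is $\Lambda$-periodic and satisfies $P(iz)=P(z)$. For an aligned tile $S$ with multiplier $u$ and an integer $L\ge1$, put $\Lambda(S,L)=5^{-L}u\Z[i]$.
\end{definition}

Let $f$ be an observable. Among all $\Lambda(S,L)$-crystals, the best approximation to $F_S$ in $L^2(S)$ is obtained by averaging. Let $\Gamma$ be the group of maps $z\mapsto i^mz+v$ with $m\in\Z$ and $v\in\Lambda(S,L)$. Define $P_S(z)$ to be the mean of $F_S$ over $\Gamma z\cap S$. Then $|P_S|\le\|f\|_\infty$. Put
\[
\delta(N,L)^2=\max_S\frac1{|S|}\int_S|F_S-P_S|^2,
\]
where $S$ ranges over the aligned tiles of level $N$. The quantity being maximized depends only on the sign of $S$.

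\begin{thm}\label{crystal}
For every observable $f$, all sufficiently large $N$, and $1\le L\le N^\beta$, we have $\delta(N,L)^2\le C_f/L$.
\end{thm}

\begin{proof}
Call a subtile of $S$ of depth $4L$ \emph{good} if $L\le\alpha_{4L}\le3L$ on it. By Lemma \ref{walk}, the other subtiles of this depth cover at most a fraction $C/L$ of $S$. If $t$ is good and has multiplier $u_t$, then $\Lambda(S,L)\subset u_t\Z[i]$. So for $\gamma\in\Gamma$ the tile $\gamma t$ is aligned and has the same index as $t$.

Fix $\gamma\in\Gamma$. Each good tile $t$ overlaps boundedly many tiles $\gamma t'$ with $t'$ good, and $|\Delta(t,\gamma t')|\le4L$. On any common subtile of level at least $J$ we have $F_S=F_{\gamma S}=F_S\circ\gamma^{-1}$. Theorem \ref{merge}, with $n=N-4L-J\ge N/2$, therefore gives
\[
\int_{S\cap\gamma S}|F_S-F_S\circ\gamma^{-1}|^2\le C_f(L^{-1}+LN^{-c_1})|S|\le C_f|S|/L.
\]
At most $C25^L$ elements $\gamma$ make $S\cap\gamma S$ nonempty, and almost every orbit has at least $25^L/C$ points in $S$. Since $|F_S(z)-P_S(z)|^2$ is at most the mean of $|F_S(z)-F_S(z')|^2$ over $z'\in\Gamma z\cap S$, summing over $\gamma$ proves the result.
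\end{proof}

To take Fourier transforms we must smooth the boundaries between crystals. Fix a Schwartz function $\varphi$ of integral one whose Fourier transform is supported in the unit disc, and put $\varphi_R(z)=R^{-2}\varphi(z/R)$.

\begin{lemma}\label{smooth}
Let $t$ range over the subtiles of level $N$ of a tile $S$, and let $R=\lambda^{N-K}$. Then
\[
\int\Big(\sum_t|1_t-1_t*\varphi_R|\Big)^2\le C\lambda^{-K}|S|.
\]
\end{lemma}

\begin{proof}
The sum is pointwise at most $1+\|\varphi\|_1$. The integral of each term is at most $CR\lambda^N=C\lambda^{-K}|t|$.
\end{proof}

\section{Hausdorff dimension of the spectrum}\label{dimension}

We can now locate the spectrum. The set we construct does not depend on $f$.

\begin{thm}\label{dimzero}
There is a Borel set $\RR\subset[0,\infty)$ of packing dimension zero on which $\rho_f$ is concentrated for every observable $f$.
\end{thm}

\begin{proof}
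For large $N$ put
\[
L=\lfloor N^{\beta/2}\rfloor,\qquad K=\lfloor\sqrt L\rfloor,\qquad m=\lfloor(N-\sqrt N)/2L\rfloor,
\]
and let $N_q=N-2Lq$ for $0\le q\le m$. Let $S$ be either of the tiles $[0,(2+i)^N,\pm]$.

As $t$ ranges over the subtiles of level $N_q$ of these two tiles, $\Lambda(t,L)$ takes at most $N+1$ values. Their dual lattices are square, with spacing $\lambda^{2L-N_q}$. Let $G_q$ be the set of points within $\lambda^{K-N_q}$ of one of these dual lattices.

Since $L\le N_q^\beta$, Theorem \ref{crystal} and Lemma \ref{smooth} show that, with $R=\lambda^{N_q-K}$,
\[
\Big\|F_S-\sum_tP_t\,(1_t*\varphi_R)\Big\|_2^2\le C_f|S|/L.
\]
The Fourier transform of the sum is supported in $G_q$. Hence
\[
\int_{\C\setminus G_q}|\widehat F_S|^2\le C_f|S|/L.
\]
Let $E_N$ be the closed set of points $k$ that lie outside $G_q$ for at most $m/\sqrt L$ of the indices $0\le q<m$. Put $B_N=\{|k|:k\in E_N\}$ and $\eta=\lambda^{K-N}$. Markov's inequality and Lemma \ref{transfer} give
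\begin{equation}\label{mass}
\rho_f\big([0,\infty)\setminus B_N^\eta\big)\le C_f/\sqrt L.
\end{equation}

We next cover the part of $E_N$ in a fixed disc. There are at most $2^m$ choices for the set of indices $q$ with $k\notin G_q$; fix one. Start with a cover by $O(\lambda^{2N_m})$ discs of radius $\lambda^{-N_m}$, and refine it successively to the radii $\lambda^{-N_{m-1}},\dots,\lambda^{-N_0}$.

A disc of radius $\lambda^{-N_{q+1}}$ is covered by $C\lambda^{4L}$ discs of radius $\lambda^{-N_q}$. Its intersection with $G_q$ needs only $CN\lambda^{2K}$ of them, because $\lambda^{-N_{q+1}}$ is the spacing of the lattices defining $G_q$. So the logarithm of the final number of discs is
\[
O\Big(N_m+m(\log N+K)+\frac m{\sqrt L}\,L\Big)=O(N/\sqrt L).
\]
It follows that the part of $B_N^\eta$ in any fixed bounded interval is covered by $\exp(O(N/\sqrt L))$ intervals of length $\lambda^{-N}$.

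Let $\RR$ be the set of points that lie in $B_N^\eta$ for all but finitely many $N\in\{2,4,8,\dots\}$. The errors in \eqref{mass} are summable along this sequence, so $\rho_f$ is concentrated on $\RR$. The covering estimate exhibits $\RR$ as a countable union of bounded sets of upper box dimension zero. Thus it has packing dimension zero.
\end{proof}

\section{The absence of sharp rings}\label{rings}

In this section we prove that no circle can carry nearly all the spectrum of an observable.

\begin{thm}\label{noring}
There is $\ep_0>0$ such that $\rho_f(\{r\})<1-\ep_0^2$ for every $r>0$ and every observable $f$ with $\|f\|_2=1$.
\end{thm}

Fix $r>0$ and an observable $f$ with $\|f\|_2=1$ and $\rho_f(\{r\})\ge1-\ep^2$. We show that under this assumption the crystals of Theorem \ref{crystal} persist over much longer ranges of scales, and that this forces $\ep$ to be bounded below. In what follows, $o(1)$ denotes a quantity that may depend on $f$ and $r$ and tends to zero as $L\to\infty$, uniformly in $N\ge2L$.

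\begin{lemma}\label{step}
Let $L$ be large and suppose $j=N-2L\ge0$. There are integers $N^+$ and $L^+\ge L^{3/2}$, with $j\le N^+-2L^+\le j+2L$, such that
\begin{equation}\label{stepa}
\delta(N^+,L^+)\le C\big(\delta(N,L)+\ep\big)+o(1).
\end{equation}
If in addition $j\le L^{0.7}$, then
\begin{equation}\label{stepb}
1\le C\big(\delta(N,L)+\ep\big)+o(1).
\end{equation}
The constant $C$ does not depend on $f$, $r$ or $\ep$.
\end{lemma}

\begin{proof}
Put $n=\lfloor L^{3/2}\rfloor$, $W=\lfloor L/2\rfloor$ and $K=\lfloor\sqrt L\rfloor$, and define
\[
N^+=N+2n-2K,\qquad L^+=L+n-W-2K.
\]
Then $N^+-2L^+=j+2W+2K$, and the stated inequalities between the parameters hold. Let $S$ be an aligned tile of level $N+2n$. We call an $L^2$ norm \emph{small} if it is at most
\[
\big(C(\delta(N,L)+\ep)+o(1)\big)\,|S|^{1/2}.
\]

\smallskip\noindent\emph{A common lattice.}
Call a subtile $t\subset S$ of level $N$ \emph{good} if $|\alpha_{2n}-n|\le W$ on it. By Lemma \ref{walk}, the others cover a fraction at most $Cn/W^2=o(1)$ of $S$. Put $\Lambda=\Lambda(S,L+n-W)$. This lattice has spacing $5^{W-L}\lambda^N$, and it is contained in $\Lambda(t,L)$ for every good $t$. So the best approximation $P_t$, taken with respect to $\Lambda(t,L)$, is a $\Lambda$-crystal.

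Let $\HH$ be the Hilbert space of $\Lambda$-crystals, with the root mean square over a period as norm. Define $h:\C\to\HH$ by $h(z)=P_t$ on each good tile $t$, and $h(z)=0$ elsewhere. With $R=\lambda^{N-K}$, put
\[
\tilde h=h*\varphi_R,\qquad G=\sum_{t\text{ good}}P_t1_t,\qquad \widetilde G=\sum_{t\text{ good}}P_t\,(1_t*\varphi_R).
\]
By the definition of $\delta$ and Lemma \ref{smooth}, the norms of $F_S-G$, $G-\widetilde G$ and $h-\tilde h$ are small.

\smallskip\noindent\emph{The envelope is nearly constant.}
For $\xi$ in the dual lattice $\Lambda^*$, let $g_\xi(z)$ be the $\xi$-th Fourier coefficient of the crystal $\tilde h(z)$. Then
\[
\widetilde G=\sum_{\xi\in\Lambda^*}g_\xi e_\xi,\qquad g_{i\xi}=g_\xi.
\]
Each $\widehat g_\xi$ is supported in the disc of radius $1/R$, which is less than half the spacing of $\Lambda^*$. Hence, for $|\kappa|\le1/R$, the Fourier transform of $\widetilde G$ at $\xi+\kappa$ equals $\widehat g_\xi(\kappa)$.

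Put $\eta=\lambda^{K-N-2n}$. By Lemma \ref{transfer}, the part of $\widehat F_S$ outside the annulus $\big||k|-r\big|\le\eta$ has small norm. The same is then true for $\widetilde G$. Let $Z$ be the set of pairs $(\xi,\kappa)$, with $|\kappa|\le1/R$, such that all four points $i^m\xi+\kappa$ lie in the annulus. Because $g_{i\xi}=g_\xi$, the part of $(\widehat g_\xi(\kappa))$ outside $Z$ has at most twice the norm just considered, and so is small.

Suppose $(\xi,\kappa)\in Z$. Since $R$ is large, $r/2\le|\xi|\le2r$. Comparing $|\xi+\kappa|^2$ with $|-\xi+\kappa|^2$ gives $|\operatorname{Re}\bar\xi\kappa|\le r\eta$. The other two points give $|\operatorname{Im}\bar\xi\kappa|\le r\eta$. Thus $|\kappa|\le3\eta$.

Let $\HH_0\subset\HH$ consist of the crystals whose frequencies satisfy $r/2\le|\xi|\le2r$. Restricting to $Z$, we obtain a function $h^*:\C\to\HH_0$ such that $h-h^*$ has small norm and the Fourier transform of $h^*$ is supported in $|\kappa|\le3\eta$.

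Let $S'$ range over the subtiles of $S$ of level $N^+$. They are convex and have diameter at most $C\lambda^{-K}/\eta$. By the Poincar\'e inequality, replacing $h^*$ by its mean on each $S'$ changes it by at most $C\lambda^{-K}\|h^*\|_2$ in norm. Let $Q_{S'}$ be the orthogonal projection onto $\HH_0$ of the mean of $h$ over $S'$. It follows that $h-\sum_{S'}Q_{S'}1_{S'}$ has small norm as an $\HH$-valued function.

The spacing of $\Lambda$ is less than $\lambda^N$, so $\int_t|Q|^2\le C|t|\,\|Q\|_\HH^2$ for every $Q\in\HH$ and every tile $t$ of level $N$. Since $h$ is constant on each such subtile of $S$, and $F_S-G$ has small norm, we conclude that
\begin{equation}\label{close}
\Big(\sum_{S'}\int_{S'}|F_{S'}-Q_{S'}|^2\Big)^{1/2}\quad\text{is small.}
\end{equation}
Now $\Lambda(S',L^+)\subset\Lambda$, so $Q_{S'}$ is a $\Lambda(S',L^+)$-crystal. Each sign accounts for at least $2/5$ of the tiles $S'$. Hence \eqref{close} implies \eqref{stepa}.

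\smallskip\noindent\emph{Each frequency occurs in few tiles.}
Suppose that $j\le L^{0.7}$, and fix $\xi\in\Lambda^*$ with $r/2\le|\xi|\le2r$. Let $c_\xi(t)$ be the $\xi$-th Fourier coefficient of $P_t$ if $t$ is good, and zero otherwise.

If $c_\xi(t)\ne0$, then $\xi$ lies in the dual of $\Lambda(t,L)$. So $5^{-L}u_t\bar\xi$ is a nonzero Gaussian integer of norm at most $4r^25^j$, where $u_t$ is the multiplier of $t$. Raising the index of $t$ by $D$ multiplies this number by $\zeta^D$, up to a unit. The result is a Gaussian integer only if $(2-i)^D$ divides the original number, and then $5^D\le4r^25^j$.

Thus the tiles with $c_\xi(t)\ne0$ have at most $j+O(1)$ different indices. By Lemma \ref{walk}, they form a fraction $O((j+1)/\sqrt n)=o(1)$ of the level $N$ subtiles of any $S'$, uniformly in $\xi$. By the Cauchy--Schwarz inequality,
\[
\|Q_{S'}\|_\HH^2=\sum_{r/2\le|\xi|\le2r}\Big|\operatorname*{mean}_{t\subset S'}c_\xi(t)\Big|^2
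\le o(1)\operatorname*{mean}_{t\subset S'}\sum_\xi|c_\xi(t)|^2\le o(1)\|f\|_\infty^2.
\]
So \eqref{close} shows that $F_S$ itself has small norm. Since $\|F_S\|_2^2=(1+o(1))|S|$, this is \eqref{stepb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noring}]
Choose an integer $p$ with $\beta(3/2)^{p-1}\ge2$. For large $N$, start from $N_0=N$ and $L_0=\lfloor N^\beta\rfloor$. Apply Lemma \ref{step} repeatedly to obtain $(N_q,L_q)$ for $1\le q\le p$.

By Theorem \ref{crystal}, $\delta(N_0,L_0)\to0$ as $N\to\infty$. The number $p$ is an absolute constant, so \eqref{stepa} gives
\[
\limsup_{N\to\infty}\delta(N_p,L_p)\le C\ep.
\]
Our choice of $p$ ensures that $L_{p-1}\ge N$ for large $N$. Hence
\[
N_p-2L_p\le N+2(L_0+\dots+L_{p-1})\le(2p+1)L_p^{2/3}\le L_p^{0.7}.
\]
We may therefore apply \eqref{stepb} to $(N_p,L_p)$. Letting $N\to\infty$ gives $1\le C\ep$ with $C$ absolute. Any positive $\ep_0<1/C$ proves the theorem.
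\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the set $\RR$ of Theorem \ref{dimzero} and remove $0$ from it. Its Hausdorff dimension is at most its packing dimension, which is zero. By ergodicity, $\sigma_f(\{0\})=0$ whenever $f$ has mean zero.

If some $\rho_f$ gave positive mass to $(0,\infty)\setminus\RR$, then by Lemma \ref{reduce} the same would hold for an observable, contrary to Theorem \ref{dimzero}. If some $\rho_f$ had an atom at $r>0$, then Lemma \ref{reduce} would contradict Theorem \ref{noring}. Finally, the set $\{k:|k|\in\RR\}$ has zero area, so $\sigma_f$ is singular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diffraction}]
Let $\omega_\TT$ be the measure obtained by decorating $\TT$. By unique ergodicity, its diffraction measure $\widehat\gamma$ does not depend on $\TT$, and so is invariant under rotations. For a smooth compactly supported function $\psi$, Dworkin's argument \cite{Dworkin,BL} identifies $|\widehat\psi|^2\widehat\gamma$ with the spectral measure of $\TT\mapsto(\psi*\omega_\TT)(0)$. Apply Theorem \ref{main} to this function minus its mean, for a sequence of functions $\psi$ whose Fourier transforms have no common zero.
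\end{proof}

\begin{thebibliography}{99}

\bibitem{BFG1} M. Baake, D. Frettl\"oh and U. Grimm, \emph{A radial analogue of Poisson's summation formula with applications to powder diffraction and pinwheel patterns}, J. Geom. Phys. \textbf{57} (2007), 1331--1343.

\bibitem{BFG2} M. Baake, D. Frettl\"oh and U. Grimm, \emph{Pinwheel patterns and powder diffraction}, Phil. Mag. \textbf{87} (2007), 2831--2838.

\bibitem{BG} M. Baake and U. Grimm, \emph{Aperiodic Order. Vol. 1: A Mathematical Invitation}, Cambridge University Press, 2013.

\bibitem{BL} M. Baake and D. Lenz, \emph{Dynamical systems on translation bounded measures: pure point dynamical and diffraction spectra}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1867--1893.

\bibitem{Baker} A. Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.

\bibitem{Dekking} F. M. Dekking, \emph{The spectrum of dynamical systems arising from substitutions of constant length}, Z. Wahrsch. Verw. Gebiete \textbf{41} (1978), 221--239.

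\bibitem{Dworkin} S. Dworkin, \emph{Spectral theory and x-ray diffraction}, J. Math. Phys. \textbf{34} (1993), 2965--2967.

\bibitem{EKM} M. Elekes, T. Keleti and A. M\'ath\'e, \emph{Self-similar and self-affine sets: measure of the intersection of two copies}, Ergodic Theory Dynam. Systems \textbf{30} (2010), 399--440.

\bibitem{FWW} N. P. Frank, S. B. G. Webster and M. F. Whittaker, \emph{Fractal dual substitution tilings}, J. Fractal Geom. \textbf{3} (2016); arXiv:1410.4708.

\bibitem{FW} N. P. Frank and M. F. Whittaker, \emph{A fractal version of the pinwheel tiling}, Math. Intelligencer \textbf{33} (2011), 7--17.

\bibitem{GD} U. Grimm and X. Deng, \emph{Some comments on pinwheel tilings and their diffraction}, J. Phys. Conf. Ser. \textbf{284} (2011), 012032.

\bibitem{LMS} J.-Y. Lee, R. V. Moody and B. Solomyak, \emph{Consequences of pure point diffraction spectra for multiset substitution systems}, Discrete Comput. Geom. \textbf{29} (2003), 525--560.

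\bibitem{MPS} R. V. Moody, D. Postnikoff and N. Strungaru, \emph{Circular symmetry of pinwheel diffraction}, Ann. Henri Poincar\'e \textbf{7} (2006), 711--730.

\bibitem{Radin94} C. Radin, \emph{The pinwheel tilings of the plane}, Ann. of Math. (2) \textbf{139} (1994), 661--702.

\bibitem{Radin95} C. Radin, \emph{Space tilings and substitutions}, Geom. Dedicata \textbf{55} (1995), 257--264.

\bibitem{Sol} B. Solomyak, \emph{Dynamics of self-similar tilings}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 695--738.

\end{thebibliography}

\end{document}
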